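\documentclass[conference]{IEEEtran}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage[hidelinks]{hyperref}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{definition}
\newtheorem{definition}{Definition}
\theoremstyle{plain}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{corollary}[definition]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[definition]{Remark}
\newtheorem{example}[definition]{Example}

\newcommand{\R}{\mathbb{R}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\tp}{\operatorname{top}}
\newcommand{\ball}{\operatorname{ball}}
\newcommand{\nm}[2]{\lVert#1\rVert_{#2}}

\begin{document}
\title{A Polytopal Realization\\of Higher Associahedra}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

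\begin{abstract}
We prove that the $2$-associahedra are the face posets of convex polytopes, as
conjectured by Bottman, and that the same holds for the categorical
$n$-associahedra of Backman, Bottman and Poliakova for every~$n$. These posets
organize the ways of composing a globular pasting scheme. Finster and Mimram
showed that pasting schemes can be recognized by the
linearity of an order relation. We encode the history of a composition by a flow,
and show that the flows whose orders are linear at all times are exactly those
which minimize an explicit norm among flows of the same divergence. The polytopes
then follow by duality. Finally, we show that they are homeomorphic to
compactified moduli spaces of arrangements of affine subspaces.
\end{abstract}

\section{Introduction}
\subsection{Higher associahedra}
The ways of bracketing a sequence of composable arrows are the faces of a convex
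polytope, the associahedron~\cite{stasheff,loday}. In a higher category, the
sequence is replaced by a pasting scheme. Cells can now be composed in several
directions, and a composition in one direction constrains those in the others.
One may ask whether the resulting bracketings still form a polytope.

In dimension~$2$, the relevant posets are the \emph{$2$-associahedra}, which
Bottman introduced in 2017 in order to describe the functoriality of Fukaya
categories~\cite{bottman}. He proved that they are abstract polytopes and that
they index the strata of his moduli spaces of witch curves~\cite{witch}, and he
conjectured that they are the face posets of convex polytopes. Bottman and
Mavrides showed that they are Eulerian~\cite{eulerian}. The strongest result we
know of is due to Backman, Bottman and Poliakova~\cite{bbp}. They define a
\emph{categorical $n$-associahedron} for every plane tree of height~$n$, that is,
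for every $n$-dimensional pasting scheme, and realize it by a complete fan, the
velocity fan. They obtain polytopes for a special class, the concentrated
$n$-associahedra; the case of multiplihedra had been treated earlier by
Forcey~\cite{forcey}. A complete fan need not come from a polytope, and to our
knowledge the conjecture has remained open, already for $n=2$.

\subsection{A realization from linear orders}
The purpose of this article is to prove the conjecture in every dimension. To
each plane tree we associate an explicit rational polytope whose face poset is
the categorical $n$-associahedron of the tree (Theorem~\ref{thm:main}).

Our approach resembles that of Finster and Mimram~\cite{fm}, who needed a
description of pasting schemes suited to type theory. They define a relation
$\triangleleft$ on the cells of an arbitrary globular set and prove that a finite
non-empty globular set is a pasting scheme exactly when this relation is a linear
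order. A recursively generated class of shapes is thus cut out of a much simpler
class by a linearity condition. We do the same for compositions. An arbitrary
antisymmetric function on pairs of vertices of the tree, which we call a flow,
determines a relation at each time $s\geq0$. It describes a composition when all
these relations give linear orders. The advantage is that flows form a vector
space, on which convexity makes sense. Our main step is to show that the
linearity condition is the optimality condition of a convex problem.

The construction gives somewhat more than the conjecture. Each polytope appears
as a facet of a centrally symmetric one, which for $n=1$ is the
permutoassociahedron of Kapranov~\cite{kapranov}, first realized by Reiner and
Ziegler~\cite{rz}. The forgetful maps to lower dimensions are induced by linear
maps of normal fans. Finally, our coordinates identify the polytope, face by
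face, with a compactified moduli space (Theorem~\ref{thm:moduli}).

Several ingredients are adapted from earlier work. Attaching lengths to brackets
gives the metric bracketings of~\cite{bbp}, of which our planar schedules are a
reformulation, although our coordinates differ from those of the velocity fan.
Ultrametrics were related to fans in~\cite{ak}, and Minkowski sums indexed by
subsets come from~\cite{postnikov}. The arguments with tight cuts follow Gale and
Fujishige~\cite{gale,fujishige}, and the passage from a minimization problem to a
fan is the mechanism behind coherent subdivisions~\cite{bs}.

\subsection{Plan of the paper}
We first recall bracketings (Section~\ref{sec:bracketings}) and describe them by
means of flows (Section~\ref{sec:schedules}). We then construct the polytopes
(Section~\ref{sec:polytopes}), compare them with moduli spaces
(Section~\ref{sec:moduli}) and mention some remaining questions
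(Section~\ref{sec:concl}).

\section{Bracketings of pasting schemes}
\label{sec:bracketings}
We give here the complete definition of the posets to be realized. No result
from~\cite{bottman,bbp} is used in the proofs.

\subsection{Trees}
Pasting schemes correspond to finite plane rooted trees~\cite{batanin}. When a
pasting scheme is written as a context as in~\cite{fm}, the vertices of its tree
are the types which occur in the context. The root is the type of objects, the
parent of $x\to_Ay$ is~$A$, and siblings are ordered by comparing their sources
for~$\triangleleft$.

We fix such a tree~$T$, of height $n\geq1$ and with $N$ vertices. We write $T_k$
for the set of vertices at level~$k$, so that $T_0$ consists of the root, and
$T_{\leq k}$ for the union of the levels up to~$k$. The parent of $u$ is $pu$,
and the order on siblings is written~$<$. A \emph{pair} always means an ordered
pair of vertices of the same level, possibly equal.

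A \emph{subtree} is a non-empty set $A\subseteq T$ closed under~$p$. Its
\emph{height} $h(A)$ is the highest level that it meets, and $\tp(A)$ is the set
of its vertices at that level. When $h(A)\geq1$ we put $A^-=A\setminus\tp(A)$ and
say that $A$ lies \emph{over}~$A^-$. We write $[u]$ for the smallest subtree
containing~$u$, and $[u,v]=[u]\cup[v]$. A subtree is a \emph{path} if it is of
the form~$[u]$, and is \emph{branched} otherwise.

\subsection{Bracketings}
A \emph{bracket} is a subtree $A$ such that, for every vertex, the children which
belong to~$A$ are consecutive (there may be none).

\begin{definition}[\cite{bottman,bbp}]
A \emph{bracketing} of~$T$ is a set $\cB$ of brackets, together with a strict
partial order $<$ on the members over~$B$ for each $B\in\cB$, such that:
\begin{enumerate}
\item[(B1)] $\cB$ contains every $[u]$ and every $T_{\leq k}$;
\item[(B2)] $\cB$ is closed under $A\mapsto A^-$;
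\item[(B3)] if the tops of two members meet, one of the two contains the other;
\item[(B4)] if $B\in\cB$ and $pu\in\tp(B)$, some member over~$B$ contains~$u$;
\item[(B5)] if $A'\subsetneq A$ are members over~$B$, every $u\in\tp(A)$ belongs
  to a member $A''\subsetneq A$ over~$B$;
\item[(B6)] two members over~$B$ are comparable if and only if their tops are
  disjoint, and $[u]<[v]$ for siblings $u<v$;
\item[(B7)] if $A_1<A_2$, and $A'_1\subseteq A_1$ and $A'_2\subseteq A_2$ are
  members of height $h(A_1)$ lying over a common bracket, then $A'_1<A'_2$.
\end{enumerate}
We write $\cB\sqsubseteq\cB'$ when $\cB\subseteq\cB'$ and the orders of~$\cB$ are
restrictions of those of~$\cB'$. The \emph{categorical $n$-associahedron}
$\cK(T)$ is the set of bracketings, ordered by the opposite of~$\sqsubseteq$.
\end{definition}

\noindent
For $n=1$ this is the face poset of an associahedron. For $n=2$, if the root has
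$r$ children which have $n_1,\ldots,n_r$ children respectively, it is Bottman's
$2$-associahedron $W_{(n_1,\ldots,n_r)}$.

\begin{example}
\label{ex:interchange}
The horizontal composite of two $2$-cells has a tree with root~$o$, two vertices
$i<j$ at level~$1$, and respective children $u$ and~$v$. There are three
bracketings. One has only the brackets required by~(B1). The two others also
contain $\{o,i,j,u\}$ and $\{o,i,j,v\}$, in one order or the other. Thus
$W_{(1,1)}$ is a segment, whose endpoints are the two sides of the exchange law.
\end{example}

\section{Schedules}
\label{sec:schedules}
We now think of a composition as a process in which vertices of~$T$ are
identified as time passes, and record this process by a vector.

\subsection{Flows}
A \emph{flow} $\tau$ assigns to each pair $(u,v)$ a real number $\tau_{uv}$, with
$\tau_{vu}=-\tau_{uv}$. Flows form a vector space~$E$. Given a flow, we define
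three functions on pairs by induction on the level. They vanish at the root, and
\begin{align*}
a(u,v)&=d(pu,pv),\\
d(u,v)&=a(u,v)+|\tau_{uv}|,\\
e(u,v)&=a(u,v)+\max(\tau_{uv},0).
\end{align*}
The larger of $e(u,v)$ and $e(v,u)$ is $d(u,v)$, the smaller is $a(u,v)$, and
$e(u,v)-e(v,u)=\tau_{uv}$. The functions associated to a second flow $\tau'$ are
written $a',d',e'$. The \emph{diameter} of a subtree~$A$ is
\[
\nm\tau A=\max\{d(u,v)\mid(u,v)\text{ is a pair in }A\}.
\]
Since $d(u,v)=\sum_i|\tau_{p^iu,p^iv}|$, this is a seminorm on~$E$. Note that
$\nm\tau{[u,v]}=d(u,v)$.

\begin{definition}
A flow is a \emph{schedule} when
\begin{equation}
\label{eq:tri}
e(u,w)\leq\max(e(u,v),e(v,w))
\end{equation}
for all $u,v,w$ of the same level. A schedule is \emph{planar} when $\tau_{uv}>0$
for all siblings $u<v$.
\end{definition}

\begin{remark}
\label{rem:linear}
Read $d(u,v)$ as the time at which $u$ and $v$ are identified, and
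$e(u,v)\leq s$ as ``at time~$s$, the vertex $v$ is a sibling of~$u$ and does not
come after it''. For any flow, two vertices whose parents have been identified
are related in at least one direction. Condition~\eqref{eq:tri} says that the
relation is transitive at every time, so that it orders the classes of siblings
linearly. The classes then form a plane tree. This is our counterpart of the
linearity criterion of~\cite{fm}.
\end{remark}

\begin{example}
\label{ex:trivial}
Let $\tau^\circ_{uv}=1$ for siblings $u<v$, and $\tau^\circ_{uv}=0$ when
$pu\neq pv$. Then $e^\circ(u,v)$ is $0$ if $u=v$ or if $v<u$ are siblings, and is
$1$ otherwise. Hence $\tau^\circ$ is a planar schedule. It composes the whole
pasting scheme at time~$1$.
\end{example}

\subsection{The bracketing of a schedule}
Let $\tau$ be a schedule. By~\eqref{eq:tri}, $d$ satisfies the ultrametric
inequality on each level. For $u\in T_k$ and $s\geq0$, we define
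\[
\ball_\tau(u,s)=\bigcup_{j\leq k}\{x\in T_j\mid d(x,p^{k-j}u)\leq s\}.
\]
This is the largest subtree of height~$k$ which contains $u$ and has diameter at
most~$s$. It lies over $\ball_\tau(pu,s)$ if $k\geq1$, and it does not change if
$u$ is replaced by another vertex of its top. We use these facts freely.

We write $\cB(\tau)$ for the set of balls. Given balls $A,A'$ over the same ball
and with disjoint tops, we put $A<A'$ when $\tau_{xy}>0$ for all $x\in\tp(A)$ and
$y\in\tp(A')$.

\begin{lemma}
If $\tau$ is a planar schedule, $\cB(\tau)$ is a bracketing.
\end{lemma}
\begin{proof}
For siblings $u<v<w$ we have $e(w,v)=0$, so that
$d(u,v)=e(u,v)\leq e(u,w)=d(u,w)$. Hence balls are brackets. Two distinct
vertices of a level have ancestors (possibly themselves) which are distinct
siblings, so they are at positive distance. Thus $\ball_\tau(u,0)=[u]$, and large
balls are the $T_{\leq k}$. This is~(B1), and (B2)--(B4) follow from the facts
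above.

For (B5), let $b=\nm\tau B$. Every ball over~$B$ has radius at least~$b$, so
$A''=\ball_\tau(u,b)$ is a ball over~$B$ contained in~$A$. If it were equal
to~$A$, then $A=\ball_\tau(u',b)\subseteq A'$ for $u'\in\tp(A')$, a
contradiction.

Let $A,A'$ be balls over~$B$ with disjoint tops and radii $s,s'$. For
$x\in\tp(A)$ and $y\in\tp(A')$ we have
\[
a(x,y)\leq b\leq\max(s,s')<d(x,y).
\]
Thus $\tau_{xy}\neq0$, and it is negative exactly when $e(x,y)\leq\max(s,s')$.
By~\eqref{eq:tri}, this condition does not depend on $x$ and~$y$. So $A$ and $A'$
are comparable. Suppose that $A<A'<A''$, and take $x,y,z$ in the respective tops.
From $e(x,y)>b$ and $e(z,y)\leq b$ we get $e(x,z)>b\geq a(x,z)$. Hence $x\neq z$
and $\tau_{xz}>0$, which proves $A<A''$. The rest of (B6), and (B7), are
immediate.
\end{proof}

\begin{lemma}
\label{lem:surj}
Every bracketing is of the form $\cB(\tau)$ for a planar schedule~$\tau$.
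\end{lemma}
\begin{proof}
Let $\cB$ be a bracketing. For $u\in T_k$, the members whose top contains~$u$
form a chain $\cB_u$ from $[u]$ to $T_{\leq k}$. We assign to each member~$A$ a
non-empty half-open interval $L(A)$, in such a way that $L(A)\subseteq L(A^-)$
and that the intervals of each $\cB_u$ partition $[0,\infty)$ in increasing
order.

The bracket $T_0$ receives $[0,\infty)$. Suppose that $L(B)=[b,b')$. For the
members $A$ over~$B$, choose numbers $b_A\in[b,b')$ which increase strictly with
inclusion and equal~$b$ on the members minimal for inclusion. Put
$L(A)=[b_A,b_{A'})$, where $A'$ is the smallest member over~$B$ strictly
containing~$A$, and $L(A)=[b_A,b')$ if there is none. When $pu\in\tp(B)$, the
members of $\cB_u$ over~$B$ form a chain. It is non-empty by~(B4), and its
smallest element is minimal among all members over~$B$ by~(B5). Their intervals
therefore partition $L(B)$, as required.

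Let $A_s(u)$ be the member of $\cB_u$ whose interval contains~$s$. It lies over
$A_s(pu)$, and equals $A_s(v)$ for every $v$ in its top. Let $D(u,v)$ be the
least $s$ with $A_s(u)=A_s(v)$, so that $D(u,v)\geq D(pu,pv)$. For
$D(pu,pv)\leq s<D(u,v)$, the brackets $A_s(u)$ and $A_s(v)$ lie over the same
bracket and have disjoint tops. They are comparable by~(B6), in a direction which
is independent of~$s$ by~(B7). Put
\[
\tau_{uv}=\pm\bigl(D(u,v)-D(pu,pv)\bigr),
\]
with the sign $+$ when $A_s(u)<A_s(v)$. For this flow $d=D$. Moreover,
$e(u,v)\leq s$ holds exactly when $A_s(u)$ and $A_s(v)$ lie over the same bracket
and $A_s(v)\leq A_s(u)$. This relation is transitive, so $\tau$ is a schedule,
and it is planar by~(B6). Its balls are the $A_s(u)$, that is, the members
of~$\cB$.

Finally, let $A<A'$ over~$B$ in~$\cB$, let $u,v$ be in their tops, and let
$b=\min L(B)$. Then $A_b(u)\subseteq A$ and $A_b(v)\subseteq A'$, so (B7) gives
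$\tau_{uv}>0$. Hence the orders agree.
\end{proof}

\subsection{Refinement}
The order on bracketings can also be read on flows.

\begin{definition}
Given flows $\tau$ and $\tau'$, we write $\tau\preceq\tau'$ when
\begin{enumerate}
\item[(a)] $\tau_{uv}>0$ implies $\tau'_{uv}>0$, and
\item[(b)] for every pair $(u,v)$ in a subtree~$A$, the equality
  $d'(u,v)=\nm{\tau'}A$ implies $d(u,v)=\nm\tau A$.
\end{enumerate}
\end{definition}

\noindent
By antisymmetry, (a) also says that $\tau'_{uv}\geq0$ implies $\tau_{uv}\geq0$.

\begin{proposition}
\label{prop:refine}
For planar schedules, $\tau\preceq\tau'$ if and only if
$\cB(\tau)\sqsubseteq\cB(\tau')$.
\end{proposition}
\begin{proof}
Suppose that $\tau\preceq\tau'$. Let $C=\ball_\tau(u,s)$ and
$C'=\ball_{\tau'}(u,\nm{\tau'}C)$, which contains~$C$. The $\tau'$-diameter
of~$C'$ is attained by a pair in~$C$. By~(b) we have $\nm\tau{C'}\leq s$, whence
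$C'=C$. Thus $\cB(\tau)\subseteq\cB(\tau')$, and the orders agree by~(a).

Conversely, suppose that $\cB(\tau)\sqsubseteq\cB(\tau')$. If $\tau_{uv}>0$, then
$\ball_\tau(u,s)<\ball_\tau(v,s)$ for $s=a(u,v)$. This also holds in
$\cB(\tau')$, which gives~(a). For~(b), let $(u,v)$ be a pair of level~$j$ in~$A$
with $d'(u,v)=\nm{\tau'}A$. Put $s=d(u,v)$ and choose $w\in\tp(A)$. The ball
$B=\ball_\tau(u,s)$ is also a $\tau'$-ball. Since it contains $u$ and~$v$, its
$\tau'$-radius is at least $\nm{\tau'}A$, so it contains the vertex of~$[w]$ at
level~$j$. Therefore $C=\ball_\tau(w,s)$ contains $u$ and~$v$. As $C$ is a
$\tau'$-ball too, its $\tau'$-radius is at least $\nm{\tau'}A$, and
$A\subseteq C$. Hence $\nm\tau A\leq s$.
\end{proof}

\section{The polytopes}
\label{sec:polytopes}
Schedules do not form a convex subset of~$E$. We show in this section that a
linear map sends them bijectively onto a smaller vector space, where they form
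the normal fan of a polytope.

\subsection{Positions}
Let $F$ be the space of vectors $y\in\R^T$ whose sum on each level is zero. The
\emph{position} of a flow is its divergence
\[
\Phi\colon E\to F,\qquad\Phi(\tau)_v=\sum_u\tau_{uv}.
\]
For a schedule, in the terms of Remark~\ref{rem:linear}, this is the integral
over time of the number of vertices before~$v$ minus the number of vertices
after~$v$. Writing $y(J)=\sum_{v\in J}y_v$, antisymmetry gives, for every
$J\subseteq T_k$,
\begin{equation}
\label{eq:cut}
\Phi(\tau)(J)=\sum_{u\in T_k\setminus J,\ v\in J}\tau_{uv}.
\end{equation}

\begin{proposition}
\label{prop:exist}
Every $y\in F$ is the position of a schedule.
\end{proposition}
\begin{proof}
We construct the schedule level by level. Suppose it defined below level~$k$.
Then $a$ is known on~$T_k$, and satisfies the ultrametric inequality. For
$s\geq0$, put $c_s(u,v)=\max(s-a(u,v),0)$, and extend this symmetric function to
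disjoint sets by summation. We prove the following claim by induction on the size
of a non-empty set $S\subseteq T_k$.

\emph{Let $s\geq0$ and $y\in\R^S$ satisfy $y(S)=0$ and
$y(J)\leq c_s(S\setminus J,J)$ for all $J\subseteq S$. Then there is an
antisymmetric $\tau$ on~$S$ with $\sum_{u\in S}\tau_{uv}=y_v$ and
$|\tau|\leq c_s$, for which \eqref{eq:tri} holds on~$S$.}

The claim is enough, since its hypothesis holds for $S=T_k$ and $s$ large. It is
clear when $S$ is a singleton. Otherwise, replace $s$ by the least non-negative
value for which the hypothesis holds. Then $y(J)=c_s(I,J)$ for some partition
$S=I\sqcup J$ into non-empty sets. This follows from minimality if $s>0$, and if
$s=0$ then $y=0$ and any partition will do. Put $\tau_{uv}=c_s(u,v)$ for $u\in I$
and $v\in J$. It remains to realize
\[
\tilde y_v=y_v-c_s(I,v)\ \text{ on }J,\qquad
\tilde y_u=y_u+c_s(u,J)\ \text{ on }I.
\]
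Both have sum zero. For $H\subseteq J$ we have
\[
\tilde y(H)\leq c_s(S\setminus H,H)-c_s(I,H)=c_s(J\setminus H,H),
\]
and for $H\subseteq I$ we have
\[
\tilde y(H)=y(H\cup J)-c_s(I\setminus H,J)\leq c_s(I\setminus H,H).
\]
The induction hypothesis thus defines $\tau$ on $I$ and on~$J$.

To check~\eqref{eq:tri}, let $m$ be its right-hand side. We have $m\geq a(u,w)$
and $e(u,w)\leq\max(s,a(u,w))$. If one of $(u,v)$ and $(v,w)$ belongs to
$I\times J$, then $m\geq s$ and we are done. Otherwise, either the three vertices
are in the same part and induction applies, or $u\in J$ and $w\in I$, in which
case $e(u,w)=a(u,w)$.
\end{proof}

\subsection{A characterization of schedules}
From now on, subtrees are supposed to have positive height. We define the
\emph{rank} of a subtree by
\[
r(A)=N\,h(A)-|A|.
\]
It satisfies $0\leq r(A)\leq N^2-N-2$. We have $r(A')<r(A)$ when $h(A')<h(A)$,
and also when $h(A')=h(A)$ and $A'\supsetneq A$. We put
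\begin{equation}
\label{eq:psi}
\varepsilon=N^{-4N^2},\qquad
\psi(\tau)=\sum_A\varepsilon^{r(A)}\,\nm\tau A,
\end{equation}
where the sum ranges over all subtrees. This is a norm on~$E$.

Consider a schedule $\tau$ and an arbitrary flow $\tau'$ with
$\Phi(\tau')=\Phi(\tau)$. We write
\begin{align*}
\Delta&=\tau'-\tau,\qquad\delta_A=\nm{\tau'}A-\nm\tau A,\\
\mu(A)&=\max\bigl(\{0,\delta_A\}\cup\{\delta_{A'}\mid r(A')<r(A)\}\bigr).
\end{align*}
Note that $r(A')<r(A)$ implies $\mu(A')\leq\mu(A)$. The next lemma says that
$\tau$ cannot be modified on a pair without increasing the diameter of the
corresponding ball or of a subtree of smaller rank.

\begin{lemma}
\label{lem:cut}
Let $u\neq v$ in $T_k$, and $C=\ball_\tau(u,d(u,v))$. Then
\[
|\Delta_{uv}|\leq N^{3(r(C)+1)}\mu(C).
\]
\end{lemma}
\begin{proof}
We proceed by induction on $r(C)$. Put $s=d(u,v)=\nm\tau C$, $S=\tp(C)$ and
$\eta=N^{3r(C)}\mu(C)$, so that $\delta_C\leq\eta$. If $s=0$, then $\tau_{uv}=0$
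and $|\tau'_{uv}|\leq\delta_C$, and we are done. Suppose that $s>0$.

A pair of distinct vertices of level less than~$k$ has a ball of smaller height
than~$C$. A pair in $S\times(T_k\setminus S)$ has a ball strictly
containing~$C$. By induction, $|\Delta|\leq\eta$ on all these pairs. In
particular, $|a'-a|\leq(k-1)\eta$ on~$T_k$.

Exchanging $u$ and $v$ if necessary, we may assume that $e(u,v)=s$. Consider
\[
I=\{x\in S\mid e(u,x)<s\},
\]
which contains $u$ but not~$v$. Let $x\in I$ and $z\in S\setminus I$.
By~\eqref{eq:tri} we have $e(x,z)\geq s$. Since also $e(x,z)\leq d(x,z)\leq s$,
we get $\tau_{xz}=s-a(x,z)$. On the other hand,
\[
\tau'_{xz}\leq d'(x,z)-a'(x,z)\leq s+\delta_C-a'(x,z).
\]
Hence $\Delta_{xz}\leq k\eta$. We have now shown that $\Delta_{xz}\leq N\eta$ for
all $x\in I$ and $z\in T_k\setminus I$. There are fewer than $N^2$ such terms,
and their sum is zero by~\eqref{eq:cut}. Each of them therefore has absolute
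value at most $N^3\eta$, and $\Delta_{uv}$ is one of them.
\end{proof}

\begin{theorem}
\label{thm:min}
On each fiber of\/~$\Phi$, the norm $\psi$ has a unique minimizer. These
minimizers are exactly the schedules.
\end{theorem}
\begin{proof}
By Proposition~\ref{prop:exist}, it is enough to show that
$\psi(\tau')>\psi(\tau)$ when $\tau$ is a schedule and $\tau'\neq\tau$ is a flow
with the same position. Let
\[
Z=\sum_A\varepsilon^{r(A)}\max(\delta_A,0).
\]
We have $Z>0$, since otherwise Lemma~\ref{lem:cut} would give $\Delta=0$.

Let $A$ be such that $\delta_A<0$, and let $(u,v)$ be a pair in~$A$ with
$d(u,v)=\nm\tau A$. The ball of this pair either has smaller height than~$A$, or
has the same height and contains~$A$. So it is equal to~$A$ or has smaller rank.
The balls of the pairs $(p^iu,p^iv)$ with $i\geq1$ have smaller height than~$A$.
Lemma~\ref{lem:cut} gives
\[
-\delta_A\leq d(u,v)-d'(u,v)\leq\sum_i|\Delta_{p^iu,p^iv}|\leq N^{3N^2}\mu(A).
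\]
Since $\delta_A<0$, the number $\mu(A)$ is zero or is some $\delta_{A'}$ with
$r(A')<r(A)$. Hence $\varepsilon^{r(A)}\mu(A)\leq\varepsilon Z$. There are at
most $2^N$ subtrees, so
\[
\psi(\tau')-\psi(\tau)\geq\bigl(1-2^NN^{3N^2}\varepsilon\bigr)Z>0.\qedhere
\]
\end{proof}

\subsection{The realization}
Recall that the \emph{normal cone} of a polytope at a point consists of the
linear forms which are maximal at this point. These cones form the \emph{normal
fan}, whose poset is opposite to the poset of non-empty faces. The \emph{carrier}
of a vector in a fan is the smallest cone containing it.

For a subtree~$A$, let $G_A\subseteq E^*$ be the convex hull of the linear forms
\begin{equation}
\label{eq:forms}
\tau\mapsto\sum_i\pm\,\tau_{p^iu,p^iv},
\end{equation}
for all pairs $(u,v)$ in~$A$ and all choices of signs. Its support function is
$\nm\cdot A$. The Minkowski sum $G=\sum_A\varepsilon^{r(A)}G_A$ thus has support
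function~$\psi$. We write $\cN$ for its normal fan, which lives in~$E$.

\begin{lemma}
\label{lem:carrier}
A flow $\tau$ belongs to the carrier of $\tau'$ in~$\cN$ if and only if
$\tau\preceq\tau'$.
\end{lemma}
\begin{proof}
The fan $\cN$ is the common refinement of the normal fans of the~$G_A$. Call a
form~\eqref{eq:forms} \emph{active} for $A$ at~$\tau$ if its value is
$\nm\tau A$. Then $\tau$ is in the carrier of~$\tau'$ if and only if, for
every~$A$, each form active at~$\tau'$ is active at~$\tau$. Now a form is active
exactly when $d(u,v)=\nm\tau A$ and all its signed terms are non-negative. So (a)
and~(b) are sufficient. Condition~(b) is necessary because the signs can always
be chosen to make the terms non-negative at~$\tau'$. For~(a), if
$\tau'_{uv}\geq0$, take $A=[u,v]$ and a form active at~$\tau'$ whose first term
is $+\tau_{uv}$.
\end{proof}

\begin{definition}
We put
\[
\Pi(T)=\{x\in F^*\mid x\circ\Phi\in G\},
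\]
and define $K(T)$ as the face of $\Pi(T)$ on which $y^\circ=\Phi(\tau^\circ)$ is
maximal.
\end{definition}

\noindent
Since $\Phi$ is surjective and $\psi$ is a norm, $\Pi(T)$ is a centrally
symmetric rational polytope of dimension $\dim F=N-n-1$.

\begin{proposition}
\label{prop:fan}
The schedules form a subfan of~$\cN$, which $\Phi$ maps isomorphically onto the
normal fan of\/ $\Pi(T)$.
\end{proposition}
\begin{proof}
For $x\in\Pi(T)$, let $\sigma_x=\{\tau\mid\psi(\tau)=x(\Phi\tau)\}$. This is the
normal cone of~$G$ at $x\circ\Phi$. By linear programming duality, $\tau$
minimizes $\psi$ on its fiber if and only if some $\lambda\in G$ vanishes on
$\ker\Phi$ and satisfies $\lambda(\tau)=\psi(\tau)$. This means that $\tau$
belongs to some~$\sigma_x$. By Theorem~\ref{thm:min}, the union of the $\sigma_x$
is the set of schedules, and $\Phi$ maps it bijectively onto~$F$.

It also follows that, for a schedule~$\tau$, the maximum of $\Phi(\tau)$ on
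$\Pi(T)$ is $\psi(\tau)$. The normal cone of $\Pi(T)$ at~$x$ is therefore
$\Phi(\sigma_x)$. Being injective on~$\sigma_x$, the map $\Phi$ is a linear
isomorphism between these two cones, and it matches their faces.
\end{proof}

\begin{theorem}
\label{thm:main}
For every plane tree~$T$, the poset of non-empty faces of the polytope $K(T)$ is
isomorphic to the categorical $n$-associahedron $\cK(T)$. In particular, every
$2$-associahedron is the face poset of a convex polytope.
\end{theorem}
\begin{proof}
By Proposition~\ref{prop:fan} and Lemma~\ref{lem:carrier}, the non-empty faces of
$K(T)$ correspond, reversing the order, to the carriers of the schedules $\tau$
with $\tau^\circ\preceq\tau$. Such a schedule is planar by~(a). Conversely,
$\cB(\tau^\circ)$ consists of the brackets required by~(B1), so that
$\cB(\tau^\circ)\sqsubseteq\cB(\tau)$ for every planar schedule~$\tau$, and
$\tau^\circ\preceq\tau$ by Proposition~\ref{prop:refine}. The faces thus
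correspond to the carriers of planar schedules. By Proposition~\ref{prop:refine}
and Lemma~\ref{lem:surj}, the assignment $\tau\mapsto\cB(\tau)$ induces an
isomorphism from these carriers, ordered by inclusion, to the bracketings ordered
by~$\sqsubseteq$.
\end{proof}

\begin{remark}
If $T$ is a path then $K(T)$ is a point. Otherwise, conditions (a) and~(b), with
$A=T$, show that the carrier of~$\tau^\circ$ is the ray which it spans. So $K(T)$
is a facet of $\Pi(T)$, of dimension $N-n-2$.
\end{remark}

\begin{example}
For the tree of Example~\ref{ex:interchange}, every flow
$(\tau_{ij},\tau_{uv})$ is a schedule and the maximal cones are the four
quadrants. Thus $\Pi(T)$ is a rectangle, and $K(T)$ is one of its sides.
\end{example}

\begin{example}
Let $T$ consist of a root with three children $1<2<3$. The planar schedules are
given by $\tau_{12}=s>0$, $\tau_{23}=t>0$ and $\tau_{13}=m=\max(s,t)$, and their
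position is $(-s-m,\,s-t,\,t+m)$. The cases $s<t$ and $s>t$ are the two
bracketings of three arrows. The six orders of the children give twelve maximal
cones, and $\Pi(T)$ is the dodecagon of~\cite{kapranov}.
\end{example}

\noindent
The general theory of polytopes now applies. For instance, the boundary complex
of $\cK(T)$ and its dual are shellable~\cite{bm}. The construction is also
compatible with truncation.

\begin{corollary}
For $1\leq k\leq n$, the map $\cK(T)\to\cK(T_{\leq k})$ which forgets the
brackets of height greater than~$k$ is induced by a linear map between the normal
fans of $K(T)$ and $K(T_{\leq k})$.
\end{corollary}
\begin{proof}
Restriction to $T_{\leq k}$ commutes with~$\Phi$. It preserves schedules, the
relation~$\preceq$, the flow~$\tau^\circ$ and the balls of height at most~$k$.
\end{proof}

\section{Moduli of arrangements}
\label{sec:moduli}
Higher associahedra were designed to describe collisions of affine subspaces. We
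now show that $K(T)$ is itself a compactified moduli space of such subspaces. We
suppose that $T$ is branched.

\subsection{Arrangements}
An \emph{arrangement} is a vector $y\in F$ such that $y_u<y_v$ for all siblings
$u<v$. A vertex $u$ of level~$k$ stands for the affine subspace of~$\R^n$ whose
first $k$ coordinates are $y_{p^{k-1}u},\ldots,y_u$. For $n=2$, an arrangement is
a family of vertical lines with marked points, up to translation.

For a branched subtree~$A$, let $|y|_A$ be the maximum of $|y_v-y_u|$ over the
pairs in~$A$. We consider the ratios
\[
\rho_{uv}^A=(y_v-y_u)/|y|_A,
\]
for all branched~$A$ and all pairs $(u,v)$ in~$A$. They embed the space of
arrangements modulo dilation in a cube. In the manner of~\cite{fmac,sinha}, we
define $\overline M(T)$ as the closure of the image. Two points of
$\overline M(T)$ lie in the same \emph{stratum} when they satisfy the same
conditions of the form
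\begin{equation}
\label{eq:stratum}
\rho^A_{uv}\leq0\quad\text{and}\quad\rho^A_{p^iu,p^iv}=0\text{ for all }i\geq1.
\end{equation}
These conditions record which subspaces have collided at the scale of~$A$, and
how the children of those are ordered.

\begin{theorem}
\label{thm:moduli}
There is a homeomorphism $\overline M(T)\to K(T)$ which maps the strata onto the
relative interiors of the faces. In particular, $\overline M(T)$ is a closed
ball.
\end{theorem}

\subsection{From arrangements to schedules}
Let $\tau$ be a schedule with position~$y$. We have
\[
y_v-y_u=\sum_w\bigl((e(w,v)-e(w,u))+(e(u,w)-e(v,w))\bigr).
\]
By~\eqref{eq:tri}, each of the two differences lies between $-e(v,u)$ and
$e(u,v)$. For $u\neq v$, the terms $w=u$ and $w=v$ both equal $\tau_{uv}$. Hence
\begin{equation}
\label{eq:est}
2\tau_{uv}-2Ne(v,u)\leq y_v-y_u\leq2Ne(u,v).
\end{equation}
We write $\asymp$ for comparability up to positive factors depending only
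on~$N$. Since $e(v,u)=a(u,v)$ when $\tau_{uv}\geq0$, we obtain the first of the
following estimates, and the second one follows by induction on the level:
\begin{equation}
\label{eq:asymp}
\begin{aligned}
e(u,v)&\asymp a(u,v)+\max(y_v-y_u,0),\\
d(u,v)&\asymp\max_i|y_{p^iv}-y_{p^iu}|.
\end{aligned}
\end{equation}
In particular, $\nm\tau A\asymp|y|_A$, and $\tau$ is planar if and only if $y$ is
an arrangement.

\begin{lemma}
\label{lem:seq}
For a sequence of planar schedules, all the ratios $\rho^A_{uv}$ converge if and
only if all the ratios $e(u,v)/\nm\tau A$ converge.
\end{lemma}
\begin{proof}
We omit the index of the sequence. The first condition says that, for every
branched~$A$, the restriction $y|_A$ converges in direction, modulo constants on
each level. The second one says that $\tau|_A$ converges in direction. Assume one
of them. For branched $A\subseteq A'$, the quotient $\nm\tau{A'}/\nm\tau A$ is
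then bounded or tends to infinity.

Fix $A$, and let $C$ be the union of the $A'\supseteq A$ of the same height for
which the quotient is bounded. By the ultrametric inequality it is bounded
for~$C$, so it is enough to prove the other condition for~$C$. Let
$1\leq j\leq h(C)$, let $w\in T_j\setminus C$, and let $x$ range over
$C\cap T_j$. Then $d(w,x)/\nm\tau C\to\infty$. Far enough in the sequence, there
are two cases.

If $pw\notin C$, then $a(w,x)>\nm\tau C$. By~\eqref{eq:tri}, neither $e(w,x)$ nor
$e(x,w)$ depends on~$x$, and neither does $\tau_{wx}$.

If $pw\in C$, then $a(w,x)\leq\nm\tau C$ and $d(w,x)$ does not depend on~$x$.
By~\eqref{eq:tri}, neither does the sign $\theta_w$ of~$\tau_{wx}$. This sign is
eventually constant. Under the second condition, this is because $e(w,x)/d(w,x)$
converges, and is equal to~$1$ or close to~$0$ according to the sign. Under the
first one, it is because $\rho^{[w,x]}_{wx}$ is eventually equal to~$\theta_w$,
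by \eqref{eq:est} and~\eqref{eq:asymp}. We have
$\tau_{wx}=\theta_w(d(w,x)-d(pw,px))$.

Modulo constants on each level, we thus eventually have $y|_C=\Psi(\tau|_C)$,
where $\Psi$ is the fixed map defined on schedules of the tree~$C$ by
\[
\Psi(\tau)_x=\sum_{w\in C}\tau_{wx}
-\sum_{w\notin C,\ pw\in C}\theta_w\,d(pw,px),
\]
with $w$ ranging over the level of~$x$. The second sum only involves lower
levels. Applying Proposition~\ref{prop:fan} to the successive truncations of~$C$,
we can invert $\Psi$ continuously, one level at a time. So $\Psi$ is a positively
homogeneous homeomorphism onto $\R^C$ modulo these constants, and $\tau|_C$
converges in direction if and only if $y|_C$ does.
\end{proof}

\subsection{From schedules to the polytope}
We use the moment map of a toric variety, in logarithmic form; see
\cite[Sections~4.1--4.2]{fulton} and \cite[Section~3]{payne}. Let $P$ be a
full-dimensional rational polytope with normal fan $\Sigma$ in a vector
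space~$V$. Then
$\overline V=\bigsqcup_{\sigma\in\Sigma}V/\operatorname{span}\sigma$ carries a
topology in which $V$ is dense, with the following two properties. First, there
is a homeomorphism $\overline V\to P$ mapping each piece onto the relative
interior of the corresponding face. Second, a sequence in~$V$ converges to a
point of $V/\operatorname{span}\sigma$ if and only if its image converges to this
point and every linear form which is non-negative and not identically zero
on~$\sigma$ tends to $+\infty$ along it.

\begin{lemma}
\label{lem:toric}
Let $g\colon V\to[0,\infty)^m$ be linear on each cone of\/~$\Sigma$. Suppose that
$v$ is in the carrier of~$v'$ if and only if the support of $g(v)$ is contained
in that of $g(v')$. Then $g$ extends to an embedding
$\overline V\to[0,\infty]^m$, and two points lie in the same piece if and only if
their images have the same infinite coordinates.
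\end{lemma}
\begin{proof}
Fix a cone $\sigma$ and a point $z$ in its relative interior. A sequence
converging to a point of $V/\operatorname{span}\sigma$ can be written $w_l+z_l$,
where $w_l\to w$ and, for each~$t$, eventually $z_l-tz\in\sigma$. If $g_i(z)>0$,
then $g_i(w_l+z_l)\to\infty$ because $g_i$ is Lipschitz. If $g_i(z)=0$, then
$g_i$ vanishes on~$\sigma$. Choose $t$ so large that every $w_l+tz$ lies in a
cone containing~$\sigma$. Then eventually $g_i(w_l+z_l)=g_i(w_l+tz)$, which tends
to $g_i(w+tz)$. So $g$ extends continuously, and the infinite coordinates form
the support of $g(z)$, which determines~$\sigma$.

Suppose that $w$ and $w'$ give the same finite coordinates. For $t$ large,
$g(w+tz)$ and $g(w'+tz)$ have the same support, so the two vectors have the same
carrier $\sigma'\supseteq\sigma$. By hypothesis, each facet of~$\sigma'$ is the
zero set of some $g_i$ on~$\sigma'$. If the facet contains~$\sigma$, this $g_i$
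takes the same value on the two vectors. The spans of these facets intersect in
$\operatorname{span}\sigma$, which therefore contains $w-w'$. The extension is
thus injective, and $\overline V$ is compact.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:moduli}]
By Lemma~\ref{lem:seq}, $\overline M(T)$ is homeomorphic to the closure of the
image of the planar schedules under the ratios $e(u,v)/\nm\tau A$.
By~\eqref{eq:asymp}, condition~\eqref{eq:stratum} corresponds to the vanishing of
this ratio. For a planar schedule, $e(u,v)=0$ if and only if $e^\circ(u,v)=0$,
and we discard these pairs.

The normal fan of $K(T)$ lives in $V=F/\R y^\circ$. By
Proposition~\ref{prop:fan}, $V$ is the set of planar schedules modulo multiples
of~$\tau^\circ$. The functions $g^A_{uv}=\nm\tau A-e(u,v)$ are non-negative,
linear on the cones of~$\cN$, and zero at~$\tau^\circ$, so they descend to~$V$.
Moreover, $g^A_{uv}$ vanishes exactly when $\tau_{uv}\geq0$ and
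$d(u,v)=\nm\tau A$. For planar schedules, (a) and~(b) together thus say that the
support of $g(\tau)$ is contained in that of $g(\tau')$. By
Lemma~\ref{lem:carrier}, the hypothesis of Lemma~\ref{lem:toric} holds.

It remains to take logarithms. Schedules correspond to the non-negative functions
$e$ on pairs which vanish on the diagonal and satisfy \eqref{eq:tri} and
\[
\min(e(u,v),e(v,u))=\max(e(pu,pv),e(pv,pu)).
\]
These conditions only involve the order of the values. Given a planar schedule,
dilate it so that the non-zero values of~$e$ exceed~$1$, and replace these values
by their logarithms. The result is a planar schedule, and another dilation
changes it by a multiple of~$\tau^\circ$. We obtain a bijection from planar
schedules modulo dilation to~$V$, under which $e(u,v)/\nm\tau A$ becomes
$\exp(-g^A_{uv})$. By Lemma~\ref{lem:toric}, the closure is homeomorphic
to~$\overline V$, and hence to $K(T)$, with strata corresponding to faces.
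\end{proof}

\section{Conclusion and future work}
\label{sec:concl}
We have realized the categorical $n$-associahedra as convex polytopes, which
proves Bottman's conjecture and its analogue in every dimension. The proof rests
on one fact: among flows with a given position, the flow which keeps the
vertices linearly ordered at all times is the one of least norm.

Some questions remain. We have not decided whether the velocity fan
of~\cite{bbp}, in its own coordinates, is the normal fan of a polytope. We have
defined $\overline M(T)$ by a closure, and for $n=2$ we have not written out the
comparison with the topology of Gromov convergence used in~\cite{witch}. The
weights in~\eqref{eq:psi} were chosen to keep the estimates short, and it would
be interesting to find vertices with small coordinates of combinatorial meaning,
as in~\cite{loday}. Finally, one would like cellular diagonals of the $K(T)$
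compatible with the inclusions of faces, with a view towards tensor products of
the higher categories that these polytopes govern.

\end{document}
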